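# The functional integral of the paperclip model and the Lukyanov–Vitchev–Zamolodchikov formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** The paperclip model is a two-component free field on the disc whose boundary values are confined to a closed curve. It is an asymptotically free boundary sigma model. In 2003, Lukyanov, Vitchev and Zamolodchikov conjectured that its one-point functions are Wronskians of an explicit Schrödinger equation. We regularise the functional integral by restricting it to rational loops with their $L^2$ volume, and we prove that it solves a deformation of this equation exactly, as a function of the size of the curve. Removing the cutoffs gives the conjectured formula for the normalised one-point functions, for all values of the parameters. We also construct the ultraviolet fixed point of the model, the hairpin brane, and prove the formula predicted for its amplitude.

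## 1. Introduction

Integrable quantum field theories in two dimensions are usually solved without using their functional integral. One postulates commuting conserved charges and looks for expressions compatible with them. Since the work of Dorey and Tateo [DT], many such expressions have taken a form known as the ODE/IM correspondence: partition functions are Wronskians of an ordinary differential equation. The equation is often found by trial, and its variable has no evident meaning in the field theory.

The probabilistic approach starts from an action and asks for a measure. For sigma models, where the field is constrained to a curved space, the measure is already hard to define (see [OA] for a recent construction of the $O(3)$ model), and exact formulas are rarely within reach. Here we derive the differential equation from the functional integral for the paperclip model. Its variable turns out to be the size of the target curve.

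### 1.1. Brane models

Consider a field $(X,Y)$ on the unit disc $\mathbb D$ with action $\frac1{4\pi}\int(|\nabla X|^2+|\nabla Y|^2)$, whose values on $\mathbb T=\partial\mathbb D$ must lie on a plane curve. The field is the harmonic extension of its boundary loop plus an independent Dirichlet free field, so only the loop needs to be understood. Write $\oint$ for the average over $\mathbb T$ and $X_0=\oint X$. The one-point function of $e^{iPX+iQY}$ at the origin is formally

$$\mathcal Z(P,Q)=\int e^{iPX_0+iQY_0}\,e^{-\mathcal E(X)-\mathcal E(Y)}\,DX\,DY,\qquad \mathcal E(X)=\sum_{m\ge1}m|\hat X(m)|^2, \tag{1.1}$$

where the integral runs over loops in the curve. The curve must be renormalised, and to first order it moves by the curve shortening flow.

### 1.2. The paperclip model

Fix $n>0$ and set

$$X=\sqrt n\,x,\qquad Y=\sqrt{n+2}\,y,\qquad p=i\sqrt n\,P,\qquad q=\sqrt{n+2}\,Q .$$

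For $0<r<1$, the *paperclip* is the curve $r\cosh x=\cos y$, $|y|<\pi/2$. According to [LVZ], the model depends on one scale $\kappa>0$, which is proportional at two loops to $r^n(1-r^2)$. Define

$$\mathcal U(t)=\frac{p^2}{4}\frac{e^t}{1+e^t}+\frac{1-q^2}{4}\frac{e^t}{(1+e^t)^2},\qquad \mathcal V_\epsilon(t)=e^{\epsilon t}(1+e^t)^n,$$

and consider the equation

$$\Psi''=(\mathcal U+\kappa^2\mathcal V_\epsilon)\Psi . \tag{1.2}$$

For $\epsilon=0$ it has unique solutions $\Psi_-$ and $\Xi$ such that

$$\Psi_-\sim e^{\kappa t}\quad(t\to-\infty),\qquad \Xi\sim\mathcal V_0^{-1/4}\exp\Big(-\kappa\int_0^t\mathcal V_0^{1/2}\Big)\quad(t\to+\infty),$$

see [Ol, Ch. 6]. Let $W(P,Q|\kappa)=\Xi\Psi_-'-\Xi'\Psi_-$. Lukyanov, Vitchev and Zamolodchikov [LVZ] conjectured that

$$\mathcal Z(P,Q)=c(\kappa)\,W(P,Q|\kappa), \tag{1.3}$$

with an explicit factor $c(\kappa)$ independent of $P,Q$. They found the equation by matching perturbative expansions and limiting cases. One such case, $n\to\infty$, is the circular brane of [LZ], which models Coulomb charging. We know of no published proof of (1.3).

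### 1.3. Definition of the functional integral

Set $Z=e^{x+iy}$ and $\rho=1-r^2$. The equation of the paperclip says that

$$U=(1-rZ)/\sqrt\rho$$

has modulus one. Let $\mathcal L_N$ be the set of loops for which $U$ is a rational function with winding number zero and exactly $N$ poles in $\mathbb D$. It is a manifold of dimension $4N+1$, and the union of the $\mathcal L_N$ is uniformly dense among contractible loops. We give $\mathcal L_N$ the Riemannian volume $d\mathrm{vol}$ of the $L^2$ metric $\oint(\delta x^2+\delta y^2)$.

The model has a small-instanton divergence, which needs its own regulator [LVZ, §2.2]. Let $\Theta=\arg(U/Z)$, the angle of the normal to the curve. We use the action

$$\mathcal A_\epsilon=n\,\mathcal E(x)+(n+2)\,\mathcal E(y)+\epsilon\big(\mathcal E(\Theta)+\mathcal E(x)\big).$$

For $\epsilon>0$ a loop that winds has infinite action, which is why only contractible loops appear. Instantons still occur in pairs. For an ultraviolet cutoff $\Lambda>0$, our definition of (1.1) is

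$$\mathcal Z_{r,\Lambda,\epsilon}(P,Q)=\sum_{N\ge0}\Big(\frac{\Lambda}{2\pi}\Big)^{2N}\int_{\mathcal L_N}e^{px_0+iqy_0}\,e^{-\mathcal A_\epsilon}\,d\mathrm{vol}. \tag{1.4}$$

Up to an overall constant, the weight amounts to multiplying the $L^2$ metric by $\Lambda/2\pi$. At $P=Q=0$, (1.4) is the total mass of a positive measure on loops.

### 1.4. Correspondence with the differential equation

Our first result is exact at finite cutoff.

**Theorem 1.1.** *Let $n,\epsilon,\Lambda>0$, $0<r<1$ and $(P,Q)\in\mathbb C^2$. Set*

$$t_*=\log\frac{1-r^2}{r^2},\qquad \kappa=\Lambda\,r^n(1-r^2)\,e^{-\epsilon t_*/2}. \tag{1.5}$$

*Then (1.4) converges absolutely and*

$$\mathcal Z_{r,\Lambda,\epsilon}(P,Q)=2\pi\sqrt{1-r^2}\;\Psi_\epsilon(t_*),$$

*where $\Psi_\epsilon$ is the solution of (1.2) that tends to $1$ at $-\infty$.*

At $\epsilon=0$, relation (1.5) is the two-loop flow equation of [LVZ], which is thus exact in this scheme. Removing both cutoffs gives (1.3).

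**Theorem 1.2.** *Fix $n,\kappa>0$. Let $r\to0$ and $\epsilon\to0$ at any relative speed, with $\Lambda$ determined by (1.5). Then $W(0,0|\kappa)\ne0$ and, locally uniformly in $(P,Q)\in\mathbb C^2$,*

$$\frac{\mathcal Z_{r,\Lambda,\epsilon}(P,Q)}{\mathcal Z_{r,\Lambda,\epsilon}(0,0)}\longrightarrow\frac{W(P,Q|\kappa)}{W(0,0|\kappa)} .$$

*In particular, $(X_0,Y_0)$ converges in law and the ratio of Wronskians is the characteristic function of the limit.*

### 1.5. The hairpin

At short distances each end of the paperclip looks like the *hairpin* $\operatorname{Re}Z=r/2$, which [LVZ] predict to be a conformal boundary condition. It has no instantons, so polynomial loops suffice.

Fix $r>0$ and put $r_N=rN^{-1/n}$. Consider the loops $Z=\frac{r_N}2(1+is)$, where $s$ is a real trigonometric polynomial of degree at most $N$. On these loops define

$$\mathbf m_N=z_N^{-1}e^{-\mathcal A_0}\,d\mathrm{vol},\qquad z_N=n^{-1/2}\prod_{k=1}^N\frac{2\pi}{nk}.$$

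The constant $z_N$ is the corresponding integral for the straight line $y=0$, per unit of $X_0$. We identify loops with their harmonic extensions, with the topology of locally uniform convergence in $\mathbb D$.

**Theorem 1.3.** *Let $n>0$.*

1. *For $\operatorname{Re}p<0$ and $q\in\mathbb C$,*
$$\lim_{N\to\infty}\int e^{px_0+iqy_0}d\mathbf m_N=2\pi\sqrt n\;r^{p}\,\frac{\Gamma(-p)\,\Gamma(1-p/n)}{\Gamma(\frac{1-p+q}2)\,\Gamma(\frac{1-p-q}2)} .$$
2. *There is a measure $\mathbf m$ such that $e^{px_0}\mathbf m_N\to e^{px_0}\mathbf m$ weakly for every $p<0$.*
3. *If $n>1$, then $e^{x_0}\mathbf m$ is invariant under $(x,y)\mapsto(x\circ\tau-\frac1n\log|\tau'|,\;y\circ\tau)$ for every conformal automorphism $\tau$ of $\mathbb D$.*

Item 1 is the hairpin amplitude of [LVZ], in units where a straight brane has mass one per unit length. For $n>1$ the limiting field is written in (5.2) in terms of Gaussian multiplicative chaos.

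### 1.6. Strategy and earlier work

Integrating over rational maps of all degrees goes back to the instanton calculus of Fateev, Frolov and Schwarz [FFS], which keeps only holomorphic maps. Our first step is to observe that a loop in the paperclip solves a Nehari problem. The theory of Adamjan, Arov and Krein [AAK] then encodes the loop by a Hankel matrix and an angle.

We next compute the measure in the action-angle coordinates of Gérard and Grellier [GG]. The nonlocal factors from the volume cancel those from the action precisely because the two stiffnesses differ by $2$.

The zero mode of the loop is then linear in the residues of a rational one-form, while the action depends only on its zeros. Passing from residues to zeros is Sklyanin's separation of variables [Sk], which also relates the $\mathbb H^3$ model to Liouville theory [RT, GKR]. It produces equation (1.2).

For the hairpin we find the random Verblunsky coefficients of Killip and Nenciu [KN]. We use their relation with multiplicative chaos, due to Chhaibi and Najnudel [CN], in the form proved by Lambert and Najnudel [LN].

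Our results concern the regularisation above, and we do not prove that other schemes have the same limit. We do not recover the factor $c(\kappa)$ in (1.3), which is sensitive to the treatment of small instantons. For the paperclip we prove convergence of the one-point functions, but not of the whole field.

## 2. Preliminary background

### 2.1. Notation

For $f,g$ holomorphic near $\overline{\mathbb D}$, with Taylor coefficients $f_m,g_m$, put $\langle f,g\rangle=\sum m f_m\bar g_m$ and $\|f\|^2=\langle f,f\rangle$. Then $\mathcal E(\operatorname{Re}f)=\mathcal E(\operatorname{Im}f)=\frac14\|f\|^2$. If $x+iy=\mathrm{const}+f+\bar g$, it follows that

$$\mathcal A_0=\tfrac{n+1}2(\|f\|^2+\|g\|^2)-\operatorname{Re}\langle f,g\rangle,\qquad \|f\|^2-\|g\|^2=\frac1\pi\int_{\mathbb T}x\,dy. \tag{2.1}$$

Let $\mathcal P_M$ be the polynomials of degree at most $M$ and $\mathcal P_M^0$ those vanishing at $0$. Let $\mathcal T_M$ be the real trigonometric polynomials of degree at most $M$. These spaces carry the Lebesgue measure of the norm of $L^2(\oint)$. By a Jacobian we mean the absolute value of a real determinant.

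Let $\mathcal S_M$ be the set of polynomials $E=\prod_{j=1}^M(1-e_jz)$ with all $e_j\in\mathbb D$. Put $E^*=\prod(z-\bar e_j)$, which equals $z^M\bar E$ on $\mathbb T$, and

$$[E,E']=\prod_{i,j}(1-e_i\bar e'_j)=e^{-\langle\log E,\log E'\rangle},\qquad (E,E')=\prod_{i,j}(e_i-e_j').$$

A trigonometric polynomial of degree at most $M$, with no zero on $\mathbb T$ and winding number zero, is uniquely of the form $cE\bar E'$ with $c\in\mathbb C$ and $E,E'\in\mathcal S_M$.

### 2.2. Determinants

**Lemma 2.1.** *Let $E,E'\in\mathcal S_M$.*

(a) *The Toeplitz determinant of $|E|^{-2}$ of any size at least $M$ equals $[E,E]^{-1}$.*

(b) *The map $(F,F')\mapsto L=F\bar E'+E\bar F'$, from $\mathcal P_M\times\mathcal P_M^0$ to complex trigonometric polynomials of degree at most $M$, has Jacobian $|[E,E']|^2$.*

(c) *The map $(F,F')\mapsto EF'-E'F$, from $\mathcal P^0_M\times\mathcal P^0_M$ to $\mathcal P^0_{2M}$, has Jacobian $|(E,E')|^2$.*

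(d) *The map $F\mapsto(\operatorname{Re}(F\bar E),\operatorname{Im}F(0))$, from $\mathcal P_M$ to $\mathcal T_M\times\mathbb R$, has Jacobian $2^{-M}[E,E]$.*

(e) *In (b), on the subspace $\operatorname{Re}L=0$,*
$$d\operatorname{Im}L=2^M\,|[E,E']|^2\,[E',E']^{-1}\,dF'\,d\operatorname{Im}F(0).$$

*Proof.* For (a), the determinants of a Bernstein–Szegő weight are constant from size $M$ on, and the strong Szegő theorem gives their value [Si, Ch. 6]. Items (b) and (c) are Sylvester determinants.

For (d), let $\gamma=F/E$. The map from $F$ to the Taylor coefficients $(\gamma_0,\dots,\gamma_M)$ is unipotent. The map from these to $\operatorname{Im}\gamma_0$ and the projection of $\operatorname{Re}\gamma$ on $\mathcal T_M$ has Jacobian $2^{-M}$. Since $\operatorname{Re}\gamma=|E|^{-2}\operatorname{Re}(F\bar E)$, this projection is the image of $\operatorname{Re}(F\bar E)$ under the Toeplitz matrix of size $2M+1$. We conclude by (a).

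For (e), write $d\operatorname{Re}L\;d\operatorname{Im}L=|[E,E']|^2\,dF\,dF'$ and apply (d) with $E'$ at fixed $F'$. ∎

### 2.3. Hankel matrices

For a function $V$ on $\mathbb T$, let $\Gamma_V=(\hat V(-j-k-1))_{j,k\ge0}$. If $V$ is rational, the rank of $\Gamma_V$ is the number of its poles in $\mathbb D$ (Kronecker's theorem, see [Pe]). If $h$ is holomorphic near $\overline{\mathbb D}$ and $V=e^{i\alpha+h-\bar h}$, the Szegő–Widom formula [Wi] gives

$$\det(1-\Gamma_V\Gamma_V^*)=e^{-\|h\|^2}. \tag{2.2}$$

For a Hankel matrix $\Gamma$, let $u$ be its first column and $\tilde\Gamma$ the Hankel matrix left after deleting that column. Thus $\Gamma\Gamma^*=\tilde\Gamma\tilde\Gamma^*+uu^*$. For $\sigma>\|\Gamma\|^2$, define

$$R(\sigma)=1-u^T(\sigma-\tilde\Gamma^*\tilde\Gamma)^{-1}\bar u,\qquad c(\sigma)=u^T(\sigma-\tilde\Gamma^*\tilde\Gamma)^{-1}\tilde\Gamma^*u .$$

The next lemma is a special case of the results of [AAK]. We include a proof to fix the formulas.

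**Lemma 2.2.** *Let $\Gamma$ be a bounded Hankel matrix of finite rank, $\sigma>\|\Gamma\|^2$ and $\alpha\in\mathbb R/2\pi\mathbb Z$. There is a unique $h$, holomorphic near $\overline{\mathbb D}$ with $h(0)=0$, such that $V=e^{i\alpha+h-\bar h}$ satisfies $\sqrt\sigma\,\Gamma_V=\Gamma$. The function $e^h$ is rational, and*

$$\sqrt\sigma\,\hat V(0)=\sqrt\sigma\,e^{i\alpha}R(\sigma)-c(\sigma). \tag{2.3}$$

*Proof.* By scaling we may take $\sigma=1$. If $h$ exists, then $k=e^{-h}$ satisfies $Vk=e^{i\alpha}\bar k$. Write the Taylor coefficients of $k$ as $(1,k')$. Comparing nonpositive frequencies gives

$$\hat V(0)+u^Tk'=e^{i\alpha},\qquad u+\tilde\Gamma k'=e^{i\alpha}\bar k'.$$

As $\|\tilde\Gamma\|<1$, the second equation has the unique solution $k'=(1-\tilde\Gamma^*\tilde\Gamma)^{-1}(e^{i\alpha}\bar u+\tilde\Gamma^*u)$. This proves uniqueness and (2.3).

Conversely, define $k'$ and $\hat V(0)$ by these equations. Since $\bar k'$ lies in the range of $\Gamma$, the function $k$ is rational with no pole in $\overline{\mathbb D}$. The Hankel matrix $\Gamma^+$ with first column $(\hat V(0),u)$ sends $k$ to $e^{i\alpha}\bar k$. At most one of its singular values exceeds $\|\Gamma\|$, so $\|\Gamma^+\|=1$.

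Nehari's theorem provides $V$ with $|V|\le1$ and the prescribed nonpositive Fourier coefficients. Comparing norms gives $Vk=e^{i\alpha}\bar k$. Suppose that $k=(z-z_0)k_1$ with $|z_0|\le1$. Then

$$Vk_1=e^{i\alpha}\,\bar z\,\bar k_1\,\frac{\bar z-\bar z_0}{1-z_0\bar z}$$

has only negative frequencies and the same norm as $k_1$, contradicting $\|\Gamma\|<1$. So we can take $h=-\log k$. ∎

**Action-angle coordinates.** We use the following result of Gérard and Grellier [GG, Theorem 1.1]. The sequences $u\in\ell^2$ whose Hankel matrix has rank $N$ form a complex manifold of dimension $2N$. Outside a null set, the nonzero eigenvalues $\lambda_j$ of $\Gamma\Gamma^*$ and $\mu_j$ of $\tilde\Gamma\tilde\Gamma^*$ satisfy

$$\lambda_1>\mu_1>\dots>\lambda_N>\mu_N>0. \tag{2.4}$$

Choose orthonormal vectors $f_j$ with $\tilde\Gamma\bar f_j=\sqrt{\mu_j}f_j$, and write $(u^T\bar f_j)^2=-\nu_je^{i\varphi_j}$ with $\nu_j>0$. There are further angles $\chi_j$, defined from $\Gamma$, such that $(\lambda,\mu,\chi,\varphi)$ is a diffeomorphism onto the product of the region (2.4) with a torus of dimension $2N$. These are Darboux coordinates, up to a constant, so the $\ell^2$ volume of the manifold is

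$$d\mathrm{vol}(u)=2^{-2N}\prod_{j=1}^Nd\lambda_j\,d\mu_j\,d\chi_j\,d\varphi_j. \tag{2.5}$$

The spectral theorem and the rank-one relation between $\Gamma\Gamma^*$ and $\tilde\Gamma\tilde\Gamma^*$ give

$$R(\sigma)=1-\sum_j\frac{\nu_j}{\sigma-\mu_j}=\prod_j\frac{\sigma-\lambda_j}{\sigma-\mu_j},\qquad c(\sigma)=-\sum_j\frac{\nu_j\sqrt{\mu_j}\,e^{i\varphi_j}}{\sigma-\mu_j}. \tag{2.6}$$

## 3. Spectral coordinates on the space of loops

### 3.1. Loops and Hankel matrices

For a loop in $\mathcal L_N$, the function $U$ is a ratio of Blaschke products of degree $N$. We write

$$U=e^{i\alpha}\frac{\bar CD}{C\bar D},\qquad C,D\in\mathcal S_N,\quad (C,D)\ne0,$$

and use $(\alpha,C,D)$ as coordinates. The trigonometric polynomial $rZ\,C\bar D$ has winding number zero, so it factors as

$$C\bar D-\sqrt\rho\,e^{i\alpha}\bar CD=rZ_0A\bar B,\qquad A,B\in\mathcal S_N. \tag{3.1}$$

Put $f=\log(A/C)$, $g=\log(B/D)$ and $h=\log(B/C)$. Then $Z=Z_0e^{f+\bar g}$ and $Z_0=e^{x_0+iy_0}$. Introduce the unimodular functions

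$$S=e^{g-\bar g},\qquad V=US=e^{i\alpha+h-\bar h}.$$

Multiplying $1-\sqrt\rho\,U=rZ$ by $S$ gives the basic identity

$$S-\sqrt\rho\,V=rZ_0e^{f+g}. \tag{3.2}$$

The right side is holomorphic in $\mathbb D$. We can therefore attach to the loop the matrix

$$\Gamma=\Gamma_S=\sqrt\rho\,\Gamma_V .$$

**Proposition 3.1.** *The map from a loop to $(\Gamma,\alpha)$ is a bijection from $\mathcal L_N$ onto the pairs with $\operatorname{rank}\Gamma=N$, $\|\Gamma\|^2<\rho$ and $\alpha\in\mathbb R/2\pi\mathbb Z$.*

*Proof.* Continue $e^{\bar g}$ from $\mathbb T$ as a rational function. It has as many zeros as poles in $\mathbb D$. These zeros are the poles of $S$, and these poles are the poles of $Z$. Hence $\operatorname{rank}\Gamma=N$. The bound $\|\Gamma_V\|<1$ follows from $|V|=1$ and (2.2).

Conversely, given $(\Gamma,\alpha)$, Lemma 2.2 determines $S=e^{g-\bar g}$ and $V$ uniquely. Set $U=V/S$ and $Z=(1-\sqrt\rho\,U)/r$. Then $rZe^{-\bar g}=(S-\sqrt\rho\,V)e^{-g}$ is holomorphic in $\mathbb D$. It has winding number zero, so it has no zeros. Thus $g$ is the function attached to this loop, and the count above shows that the loop lies in $\mathcal L_N$. ∎

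### 3.2. The action and the zero mode

Put $\Delta_\sigma=\prod_j(1-\lambda_j/\sigma)$. By (2.2),

$$\Delta_1=e^{-\|g\|^2},\qquad \Delta_\rho=e^{-\|h\|^2}=\frac{[B,B][C,C]}{|[B,C]|^2}. \tag{3.3}$$

**Lemma 3.2.** *We have $\|f\|=\|g\|$ and $e^{-\mathcal A_\epsilon}=\Delta_1^{n+1}\Delta_\rho^{\epsilon}\,e^{\operatorname{Re}\langle f,g\rangle}$.*

*Proof.* The loop lifts to a closed loop in the universal cover of the curve, where every one-form is exact. Hence $\int x\,dy=\int\Theta\,dx=0$. The first equality and (2.1) give $\|f\|=\|g\|$ and the claim for $\epsilon=0$.

Next, $\arg V=\Theta+y_0+\tilde x$, where $\tilde x=\operatorname{Im}(f+g)$ is the harmonic conjugate of $x$. The cross term in $\mathcal E(\Theta+\tilde x)$ is a multiple of $\int\Theta\,dx$. Therefore $\mathcal E(\Theta)+\mathcal E(x)=\mathcal E(\arg V)=\|h\|^2$. ∎

For a loop satisfying (2.4), set $\mu_0=\rho$, $\varphi_0=\alpha$ and

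$$w=r^2,\qquad v_k=\frac{r^2}{1-\lambda_k},\qquad w_j=\frac{r^2}{1-\mu_j}.$$

Then $1=w_0>v_1>w_1>\dots>v_N>w_N>w$ and $R(1)=\prod_{k=1}^N w_k/v_k$. Define $m_0,\dots,m_N$ by

$$\frac{\prod_{k=1}^N(v-v_k)}{\prod_{j=0}^N(v-w_j)}=\sum_{j=0}^N\frac{m_j}{v-w_j}. \tag{3.4}$$

They are positive by interlacing, and their sum is $1$.

**Lemma 3.3.** *We have $rZ_0=R(1)(1-\xi)$, where $\xi=\sum_{j=0}^Nm_j\sqrt{\mu_j}\,e^{i\varphi_j}$.*

*Proof.* By (3.2), $rZ_0=\hat S(0)-\sqrt\rho\,\hat V(0)$. Apply (2.3) to $S$, with $\sigma=1$ and angle $0$, and to $V$, with $\sigma=\rho$. Using (2.6), we obtain the claimed formula with

$$m_0=\frac{R(\rho)}{R(1)},\qquad m_j=\frac{r^2\nu_j}{R(1)(1-\mu_j)(\rho-\mu_j)}\quad(j\ge1).$$

These numbers are the residues at $\mu_j$ of the one-form

$$-\frac{r^2R(\sigma)\,d\sigma}{R(1)(\sigma-1)(\sigma-\rho)}.$$

This form has one more pole, at $\sigma=1$ with residue $-1$, and its zeros are the $\lambda_k$. In the coordinate $v=r^2/(1-\sigma)$ it is therefore (3.4) multiplied by $dv$. ∎

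### 3.3. The volume form

**Proposition 3.4.** *On $\mathcal L_N$,*

$$e^{-\mathcal A_\epsilon}d\mathrm{vol}=\rho^{2N+\frac12}\,\frac{d\varphi_0}{|1-\xi|}\prod_{k=1}^N(1-\lambda_k)^n\Big(1-\frac{\lambda_k}\rho\Big)^{\epsilon}\frac{d\lambda_k}{\rho-\lambda_k}\,\frac{d\mu_k}{\rho-\mu_k}\,d\chi_k\,d\varphi_k .$$

*Proof.* We change variables from $(\alpha,C,D)$ to $(\alpha,C,B)$, and then to $(\alpha,u)$. None of the Jacobians below vanishes, so the exceptional set in (2.4) can be ignored.

**Step 1: the volume in the coordinates $(\alpha,C,D)$.** A variation of the loop gives $\delta\arg U=T/|CD|^2$, where

$$T=\operatorname{Im}(F\,\overline{CD})\in\mathcal T_{2N},\qquad F=i\,\delta\alpha\,CD+2(C\,\delta D-D\,\delta C).$$

Note that $\operatorname{Re}F(0)=0$. Lemma 2.1(c), and Lemma 2.1(d) applied to $-iF$, give

$$dT=2^{2N}[CD,CD]\,|(C,D)|^2\,d\alpha\,dC\,dD. \tag{3.5}$$

Moreover,

$$|\delta\log Z|=\frac{\sqrt\rho}{|rZ|}\,|\delta\arg U|=\frac{\sqrt\rho}{|rZ_0|}\,\frac{|T|}{|ABCD|}.$$

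Lemma 2.1(a), with size $4N+1$, now yields

$$d\mathrm{vol}=\Big(\frac{\sqrt\rho}{|rZ_0|}\Big)^{4N+1}[ABCD,ABCD]^{-1/2}\,dT. \tag{3.6}$$

**Step 2: from $D$ to $B$.** Fix $\alpha$ and $C$, and put $F=rZ_0A$. Equation (3.1) reads

$$F\bar B-C\bar D+\sqrt\rho\,e^{i\alpha}\bar CD=0.$$

By Lemma 2.1(b), the derivative of the left side in $(F,B)$ has Jacobian $|rZ_0|^{2N}|[A,B]|^2$. Its derivative in $(F,D)$ is

$$C\bar B\Big(\frac{\delta F}{C}-\bar k+\sqrt\rho\,Vk\Big),\qquad k=\frac{\delta D}{B}.$$

Write this as $F_1\bar B+C\bar F_2$, as in Lemma 2.1(b), and let $\Pi_-$ be the projection on negative frequencies. Then $F_1-\delta F$ depends only on $\delta D$, and

$$F_2/B=-k+\overline{\Pi_-(\sqrt\rho\,Vk)} .$$

The last term is an antilinear operator on functions vanishing at $0$, given by the symmetric matrix $\tilde\Gamma$. Its range lies in $\mathcal P_N^0/B$, and its nonzero eigenvalues over $\mathbb R$ are $\pm\sqrt{\mu_j}$. So the derivative in $(F,D)$ has Jacobian $|[B,C]|^2\prod(1-\mu_j)$. The implicit function theorem gives

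$$dD=\frac{|rZ_0|^{2N}\,|[A,B]|^2}{|[B,C]|^2\prod_{j=1}^N(1-\mu_j)}\,dB. \tag{3.7}$$

**Step 3: from $(B,C)$ to $u$.** Since $V=e^{i\alpha}\bar CB/(C\bar B)$, we have $\delta\arg V=T'/|BC|^2$, and (3.5) holds for $T'$ with $B$ in place of $D$. Write $iT'=F\bar B^2+C^2\bar F'$ as in Lemma 2.1(b), with $M=2N$. Then

$$e^{-i\alpha}\delta V=\frac{iT'}{(C\bar B)^2}=\frac F{C^2}+\frac{\bar F'}{\bar B^2}.$$

The last term is $e^{-i\alpha}\Pi_-\delta V$, and $\Pi_-V$ has coefficients $u/\sqrt\rho$. Hence Lemma 2.1(a) gives $[B,B]^{-4}dF'=\rho^{-2N}d\mathrm{vol}(u)$. By (2.3), at fixed $u$,

$$\operatorname{Im}F(0)=\operatorname{Im}\big(e^{-i\alpha}\delta\hat V(0)\big)=R(\rho)\,\delta\alpha.$$

Lemma 2.1(e) therefore gives

$$dT'=2^{2N}\,|[B,C]|^8\,R(\rho)\,\rho^{-2N}\,d\mathrm{vol}(u)\,d\alpha.$$

By (3.3), $[BC,BC]=\Delta_\rho|[B,C]|^4$. Comparing the two expressions for $dT'$, we get

$$dB\,dC=\frac{|[B,C]|^4\,R(\rho)}{\Delta_\rho\,|(B,C)|^2}\,\rho^{-2N}\,d\mathrm{vol}(u). \tag{3.8}$$

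**Step 4: cancellation.** Multiply (3.1) by $z^N$, evaluate at the zeros of $C^*$ and take the product. This gives

$$|rZ_0|^N\,|[A,C]|\,|(B,C)|=[C,C]\,|(C,D)|.$$

In particular $(B,C)\ne0$. Combining this with (3.5)–(3.8) and (2.5),

$$d\mathrm{vol}=\frac{\sqrt\rho}{|rZ_0|}\,\frac{R(\rho)\,\mathcal R}{\Delta_\rho\prod(1-\mu_k)}\;d\alpha\prod_k d\lambda_k\,d\mu_k\,d\chi_k\,d\varphi_k,$$

where

$$\mathcal R=\frac{[CD,CD]\;\big|[A,B][A,C][B,C]\big|^2}{[C,C]^2\,[ABCD,ABCD]^{1/2}} .$$

Expand $\log\mathcal R$ bilinearly in $\log A,\log B,\log C,\log D$. The result is

$$\log\mathcal R=-\operatorname{Re}\langle f,g\rangle+\tfrac12\|f\|^2-\tfrac12\|g\|^2+\|h\|^2 .$$

By Lemma 3.2 and (3.3), $e^{-\mathcal A_\epsilon}\mathcal R=\Delta_1^{n+1}\Delta_\rho^{\epsilon-1}$. It remains to use Lemma 3.3 together with

$$\frac{\Delta_1}{\prod(1-\mu_k)}=R(1),\qquad \frac{R(\rho)}{\Delta_\rho^2}=\frac{\rho^{2N}}{\prod(\rho-\lambda_k)(\rho-\mu_k)} .\qquad\blacksquare$$

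## 4. Correspondence with the differential equation

### 4.1. Integration over the angles

Put $a_\pm=(1-p\mp q)/2$. By Lemma 3.3,

$$\frac{e^{px_0+iqy_0}}{|1-\xi|}=w^{-p/2}\prod_{k=1}^N\Big(\frac{w_k}{v_k}\Big)^p\,(1-\xi)^{-a_+}(1-\bar\xi)^{-a_-}.$$

Let $\ell_j=w_j-w$ and $s_j=m_j^2\mu_j=m_j^2\ell_j/w_j$. The average of the last two factors over $\varphi_0,\dots,\varphi_N$ is the Lauricella function

$$G(s)=\sum_{\mathbf k\in\mathbb N^{N+1}}(a_+)_{|\mathbf k|}(a_-)_{|\mathbf k|}\prod_{j=0}^N\frac{s_j^{k_j}}{(k_j!)^2}.$$

It is analytic for $\sum\sqrt{|s_j|}<1$, and here $\sum\sqrt{s_j}\le\sqrt{1-w}$. With $\vartheta_j=s_j\partial_{s_j}$ and $\vartheta=\sum\vartheta_j$, the series shows that

$$\vartheta_j^2G=s_j\,G^\sharp,\qquad G^\sharp:=(\vartheta+a_+)(\vartheta+a_-)G. \tag{4.1}$$

Let $\omega(v)=v(1-v)$, so that $d\mu_k/(\rho-\mu_k)=dw_k/\omega(w_k)$. With $v_{N+1}=w$, we have to compute

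$$I_N(v_1,\dots,v_N;w)=w^{-p/2}\int G(s)\prod_{k=1}^N\Big(\frac{w_k}{v_k}\Big)^p\,\mathbf 1_{\{v_{k+1}<w_k<v_k\}}\frac{dw_k}{\omega(w_k)} .$$

### 4.2. Separation of variables

Write $v_k=1/(1+e^{t_k})$, so that $t_1<\dots<t_{N+1}=t_*$. Let $\psi$ be the solution of $\psi''=\mathcal U\psi$ that tends to $1$ at $-\infty$. Let $K(t',\cdot)$ be the solution of the same equation that vanishes at $t'$ with derivative $1$.

**Proposition 4.1.** *We have $I_N=\psi(t_1)\prod_{k=1}^NK(t_k,t_{k+1})$.*

*Proof.* For $w=1/(1+e^t)$ we have $\partial_t=-\omega(w)\partial_w$. Abbreviate $\omega=\omega(w)$ and $\omega'=1-2w$. A direct computation gives

$$(\partial_t^2-\mathcal U)(w^{-p/2}J)=w^{-p/2}\omega\,\mathcal HJ,\qquad \mathcal H=\omega\,\partial_w^2+\big(\omega'-p(1-w)\big)\partial_w-a_+a_- .$$

We show that $\mathcal H$ annihilates $w^{p/2}I_N$.

**Step 1: a pointwise identity.** Regard $G$ as a function of $w,w_0,\dots,w_N$, with the zeros $v_k$ fixed. Let $\omega_j=\omega(w_j)$ and

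$$\eta_j=\frac{\vartheta_jG}{\ell_j}=\frac{m_j^2}{w_j}\,\partial_{s_j}G .$$

We claim that

$$\mathcal HG=\sum_{j=0}^N\omega_j\Big(\frac p{w_j}+\partial_{w_j}\Big)\eta_j. \tag{4.2}$$

By (3.4), $\partial_{w_j}m_i=m_i/(w_i-w_j)$ for $i\neq j$. The derivative $\partial_{w_j}m_j$ is then determined by $\sum m_i=1$. So, on functions of $s$,

$$\partial_w=-\sum_j\frac{\vartheta_j}{\ell_j},\qquad \partial_{w_j}=\Big(\frac1{\ell_j}-\frac1{w_j}\Big)\vartheta_j+2\sum_{i\ne j}\frac{\vartheta_i-\frac{m_i}{m_j}\vartheta_j}{w_i-w_j}. \tag{4.3}$$

The right side of (4.2) splits as $\Sigma_1+\Sigma_2+\Sigma_3$ below. We use $\omega_j=\omega+\omega'\ell_j-\ell_j^2$ and symmetrisation in $\Sigma_1$, and (4.1) and symmetrisation in $\Sigma_2$. Sums over $i\ne j$ run over ordered pairs.

$$\Sigma_1=2\sum_{i\ne j}\frac{\omega_j}{\ell_j}\frac{\vartheta_i\vartheta_jG}{w_i-w_j}=\sum_{i\ne j}\Big(\frac{\omega}{\ell_i\ell_j}+1\Big)\vartheta_i\vartheta_jG,$$

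$$\Sigma_2=-2\sum_{i\ne j}\frac{(1-w_j)m_im_j}{w_i-w_j}\,G^\sharp=-\Big(1-\sum_jm_j^2\Big)G^\sharp,$$

$$\Sigma_3=\sum_j\Big[\frac{\omega_j}{\ell_j^2}(\vartheta_j^2-\vartheta_j)+\frac{1-w_j}{\ell_j}(p\vartheta_j-\vartheta_j^2)\Big]G .$$

Since $\partial_w^2G=\sum_{i,j}\vartheta_i\vartheta_jG/(\ell_i\ell_j)-\sum_j\vartheta_jG/\ell_j^2$, we find

$$\Sigma_1+\Sigma_3=(\mathcal H+a_+a_-)G+\big(\vartheta^2+(1-p)\vartheta\big)G-\sum_j\frac{w_j}{\ell_j}\vartheta_j^2G .$$

The last sum equals $\sum m_j^2\,G^\sharp$ by (4.1). Adding $\Sigma_2$ and using $a_++a_-=1-p$ proves (4.2).

**Step 2: integration.** We have $w_0=1$, so the term $j=0$ in (4.2) vanishes. For $N=0$ this shows that $I_0$ solves $I_0''=\mathcal UI_0$. It tends to $1$ as $w\to1$, so $I_0=\psi$.

For $N\ge1$, let $\Omega=\prod_{k=1}^Nw_k^p/\omega_k$, let $\Omega'$ be the same product over $k<N$, and put $J(w)=\int\Omega\,G$. By (4.2),

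$$\Omega\,\mathcal HG=\sum_{j\ge1}\partial_{w_j}(\Omega\,\omega_j\eta_j).$$

Each term is integrable, since the $m_i$ are bounded and their derivatives are $O(\max_j|w_j-w_{j+1}|^{-1})$. The function $\eta_j$ vanishes when $w_j$ equals one of $v_1,\dots,v_N$, because $m_j$ does. So only the endpoint $w_N=w$ contributes, and

$$\int\Omega\,\mathcal HG=-w^p\int\Omega'\,\eta_N\big|_{w_N=w}.$$

The lower limit of the $w_N$ integral also depends on $w$. Differentiating it gives

$$\mathcal HJ=\int\Omega\,\mathcal HG-w^p\int\Omega'\,\big(2\partial_wG+\partial_{w_N}G\big)\big|_{w_N=w}.$$

At $w_N=w$ we have $s_N=0$. There (4.3) gives $\partial_wG=-\sum_j\eta_j$ and $\partial_{w_N}G=\eta_N+2\sum_{j<N}\eta_j$. Thus $2\partial_wG+\partial_{w_N}G=-\eta_N$, and $\mathcal HJ=0$.

**Step 3: initial conditions.** Let $t_*\downarrow t_N$. The range of $w_N$ shrinks to the point $v_N$ and has mass $t_*-t_N$ for $dw_N/\omega_N$. In the limit, the zero $v_N$ cancels the pole $w_N$ in (3.4). By dominated convergence,

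$$\frac{I_N}{t_*-t_N}\longrightarrow I_{N-1}(v_1,\dots,v_{N-1};v_N).$$

Together with Step 2, this gives $I_N=I_{N-1}(v_1,\dots,v_{N-1};v_N)\,K(t_N,t_*)$. We conclude by induction. ∎

### 4.3. Proof of Theorems 1.1 and 1.2

In the variables $t_k$,

$$1-\lambda_k=r^2(1+e^{t_k}),\qquad 1-\frac{\lambda_k}\rho=e^{t_k-t_*},\qquad \frac{|d\lambda_k|}{\rho-\lambda_k}=dt_k .$$

The $2N+1$ angles contribute $(2\pi)^{2N+1}$. By Propositions 3.4 and 4.1, the $N$-th term of (1.4) is

$$2\pi\sqrt\rho\;\kappa^{2N}\int_{t_1<\dots<t_N<t_*}\psi(t_1)\prod_{k=1}^NK(t_k,t_{k+1})\,\mathcal V_\epsilon(t_k)\,dt_k,$$

with $\kappa$ as in (1.5). Fubini's theorem is justified by the case $p=q=0$, where the integrand is positive, because $e^{px_0+iqy_0}$ is bounded.

For $t'<t\le t_*$ we have $|K(t',t)|\le C(t-t')$, $|\psi(t)|\le C$ and $\mathcal V_\epsilon(t)\le Ce^{\epsilon t}$. The $N$-th term is therefore $O(C^N/N!^2)$, with a new constant $C$. Apart from the factor $2\pi\sqrt\rho$, the sum is the Neumann series at $t_*$ of

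$$\Psi(t)=\psi(t)+\kappa^2\int_{-\infty}^tK(t',t)\,\mathcal V_\epsilon(t')\,\Psi(t')\,dt' .$$

The solution of this equation is $\Psi_\epsilon$, which proves Theorem 1.1.

When $r\to0$ we have $t_*\to\infty$. Theorem 1.2 thus follows from Theorem 1.1, Lemma A.1 and Lévy's continuity theorem. ∎

## 5. The hairpin

### 5.1. The regularised measure

Factor $1+is=\zeta_0A\bar B$ with $A,B\in\mathcal S_N$. The function $\gamma_N=\zeta_0A/B$ has real part $|B|^{-2}$ on $\mathbb T$. Conversely, given $B$ and $\operatorname{Im}\zeta_0$, Lemma 2.1(d) gives a unique $F\in\mathcal P_N$ with $\operatorname{Re}(F\bar B)=1$ and $\operatorname{Im}F(0)=\operatorname{Im}\zeta_0$. It has no zero in $\overline{\mathbb D}$, since $\operatorname{Re}(F/B)>0$. So $(\operatorname{Im}\zeta_0,B)$ are global coordinates.

As in Lemma 3.2, (2.1) gives $[A,A]=[B,B]$ and $e^{-\mathcal A_0}=[B,B]^{n+1}|[A,B]|^{-1}$. Lemma 2.1(a) and (e) give

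$$d\mathrm{vol}=|\zeta_0|^{-2N-1}[AB,AB]^{-1/2}\,ds,\qquad ds=2^N|\zeta_0|^{2N}\frac{|[A,B]|^2}{[B,B]}\,d\operatorname{Im}\zeta_0\,dB .$$

Hence $e^{-\mathcal A_0}d\mathrm{vol}=2^N[B,B]^{n-1}|\zeta_0|^{-1}\,d\operatorname{Im}\zeta_0\,dB$.

Parametrise $B=B_N$ by its Verblunsky coefficients $\alpha_k\in\mathbb D$, through $B_0=1$ and $B_k=B_{k-1}-\alpha_kz^k\overline{B_{k-1}}$ on $\mathbb T$. Put $\varrho_N=\prod_{k\le N}(1-|\alpha_k|^2)$. We have $[B,B]=\prod(1-|\alpha_k|^2)^k$ and $\oint|B|^{-2}=\varrho_N^{-1}$, see [Si]. The recursion also gives $dB=\prod(1-|\alpha_k|^2)^{k-1}d^2\alpha_k$. Since $y_0=\arg\zeta_0$, we get $|\zeta_0|=1/(\varrho_N\cos y_0)$ and

$$\mathbf m_N=\sqrt n\,\frac{dy_0}{\cos y_0}\prod_{k=1}^N\frac{nk}\pi(1-|\alpha_k|^2)^{nk-1}d^2\alpha_k,\qquad |y_0|<\frac\pi2. \tag{5.1}$$

The $\alpha_k$ are thus independent, with the law of [KN] for $\beta=2n$.

### 5.2. Proof of Theorem 1.3

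**The amplitude.** By (5.1), the integral in item 1 equals

$$\sqrt n\,\Big(\frac{r_N}2\Big)^p\int_{-\pi/2}^{\pi/2}(\cos y)^{-p-1}e^{iqy}\,dy\;\prod_{k=1}^N\frac{nk}{nk-p}.$$

Cauchy's beta integral evaluates the integral over $y$ as

$$\frac{\pi\,2^{1+p}\,\Gamma(-p)}{\Gamma(\frac{1-p+q}2)\,\Gamma(\frac{1-p-q}2)}.$$

The product is asymptotic to $\Gamma(1-p/n)N^{p/n}$. This proves item 1.

**Convergence of the field.** Use a single infinite sequence $(\alpha_k)$ for all $N$. In $\mathbb D$ we have $e^{x+iy}=\frac{r_N}2\gamma_N|B_N|^2$. The following limits hold almost surely.

- The functions $-2\log|B_N|$ converge locally uniformly to a centred Gaussian harmonic function $\phi$ with covariance $-\frac2n\log|1-z\bar z'|$ [LN, Proposition 2 and §1.2].
- The probability measures $\varrho_N|B_N|^{-2}\frac{d\theta}{2\pi}$ converge weakly [Si, Theorem 1.7.8]. Hence $\varrho_N\gamma_N$ converges to a function with positive real part.
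- The sequence $N^{1/n}\varrho_N$ has a positive limit, because the variables $-\log(1-|\alpha_k|^2)$ are independent exponentials with means $1/(nk)$.

So the field converges, and we let $\mathbf m$ be the distribution of the limit. Item 1 with exponent $2p$ gives uniform integrability of $e^{px_0}$. This proves item 2.

**Conformal covariance.** Let $n>1$. By [LN, Theorem 2] with exponent $-2$, the measures $|B_N|^{-2}\frac{d\theta}{2\pi}$ divided by their expected mass converge almost surely to the multiplicative chaos

$$\mathsf M[\phi]=\lim_{a\uparrow1}\,(1-a^2)^{1/n}e^{\phi(ae^{i\theta})}\frac{d\theta}{2\pi}.$$

The expected mass is $\prod\frac{nk}{nk-1}\sim\Gamma(1-\frac1n)N^{1/n}$. With $\gamma_0=\mathsf M(\mathbb T)\tan y_0$, the limiting field is therefore

$$e^{x+iy}=\frac r2\,\Gamma\Big(1-\frac1n\Big)\,e^{-\phi}\,\gamma,\qquad \gamma(z)=i\gamma_0+\int_{\mathbb T}\frac{\zeta+z}{\zeta-z}\,\mathsf M(d\zeta). \tag{5.2}$$

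Since $dy_0/\cos y_0=d\gamma_0/|\gamma(0)|$, the measure $e^{x_0}\mathbf m$ is a constant multiple of the image of $d\gamma_0\otimes\mathbb P(d\phi)$.

Rotations clearly preserve this measure, so let $\tau(z)=(z+b)/(1+\bar bz)$. Put $\phi'=\phi\circ\tau+\frac1n\log|\tau'|$. The change of coordinates formula for chaos [BP] gives $\mathsf M[\phi']=|\tau'|^{-1}\tau^*\mathsf M[\phi]$. Thus $\gamma\circ\tau$ is given by (5.2) for $\phi'$, with $\gamma_0$ translated by a function of $\phi$.

Subtracting $\phi'(0)$ from $\phi'$ and multiplying $\gamma$ by $e^{-\phi'(0)}$ leaves $(x,y)$ unchanged. In terms of the new constant $\gamma_0'$, the measure is $d\gamma_0'\otimes e^{\phi'(0)}\mathbb P(d\phi)$.

Now $e^{\phi'(0)}=(1-|b|^2)^{1/n}e^{\phi(b)}$ has mean one. By the Cameron–Martin theorem, this weight shifts $\phi$ by $-\frac2n\log|1-\bar bz|$. Composed with $\tau$, the shift cancels $\frac1n\log|\tau'|$ up to a constant. Finally, $\phi\circ\tau-\phi(b)$ has law $\mathbb P$. So the new pair again has distribution $d\gamma_0'\otimes\mathbb P$, which proves item 3. ∎

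## Appendix A. Auxiliary results

We display the dependence of solutions on $(p,q)$, and write $W(p,q)$ for the Wronskian. Note that $\mathcal U=0$ when $(p,q)=(0,1)$.

**Lemma A.1.** *Fix $n,\kappa>0$. As $\epsilon\to0$ and $t\to\infty$ jointly,*

$$\frac{\Psi_\epsilon(t;p,q)}{\Psi_\epsilon(t;0,1)}\longrightarrow\frac{W(p,q)}{W(0,1)}$$

*locally uniformly in $(p,q)$. Moreover $W(0,0)\ge W(0,1)>0$.*

*Proof.* Put $\Psi_0=\Psi_-$ and take $0\le\epsilon\le\frac12$. The function $\Phi_\epsilon=\Psi_\epsilon(\cdot\,;0,1)$ is positive and increasing. Its logarithmic derivative $\beta_\epsilon$ solves $\beta_\epsilon'=\kappa^2\mathcal V_\epsilon-\beta_\epsilon^2$.

Since $\mathcal V_\epsilon$ is increasing, so is $\kappa^2\mathcal V_\epsilon\Phi_\epsilon^2-\Phi_\epsilon'^2$, and this function vanishes at $-\infty$. Hence $\beta_\epsilon\le\kappa\mathcal V_\epsilon^{1/2}$. Comparison with a constant potential on $[t-1,t]$ gives $\beta_\epsilon(t)\ge k\tanh k$, where $k=\kappa\mathcal V_\epsilon(t-1)^{1/2}$. So, uniformly in $\epsilon$,

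$$\beta_\epsilon(t)\ge\underline\beta(t):=\begin{cases}c\,e^{t/2},&t\le0,\\ c\,e^{nt/2},&t\ge0.\end{cases}$$

The $\beta_\epsilon$ are locally bounded and equicontinuous. Any limit point as $\epsilon\to0$ is the logarithmic derivative of a positive increasing solution of $\Phi''=\kappa^2\mathcal V_0\Phi$. Such a solution is a multiple of $\Phi_0$, so $\beta_\epsilon\to\beta_0$ locally uniformly.

The ratio $H_\epsilon=\Psi_\epsilon/\Phi_\epsilon$ solves

$$H_\epsilon(t)=1+\int_{-\infty}^tk_\epsilon(t',t)\,\mathcal U(t')H_\epsilon(t')\,dt',\qquad k_\epsilon(t',t)=\int_{t'}^t\exp\Big(-2\int_{t'}^{s}\beta_\epsilon\Big)ds .$$

We have $0\le k_\epsilon(t',t)\le1/(2\underline\beta(t'))$ and $|\mathcal U(t)|\le C\min(1,e^t)$. Thus $|\mathcal U|/\underline\beta$ is integrable, and the Neumann series is dominated uniformly in $\epsilon$ and $t$. It follows that $H_\epsilon(t)\to H_0(\infty)$, locally uniformly in $(p,q)$.

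It remains to identify $H_0(\infty)$. We have $(\Psi_-/\Xi)'=W/\Xi^2$, and the asymptotics of $\Xi$ do not depend on $(p,q)$. Integrating gives $H_0(\infty)=W(p,q)/W(0,1)$. Here $W(0,1)>0$, because $\Phi_0$ does not decay at $+\infty$. Finally $\mathcal U\ge0$ when $p=q=0$, so in that case $H_0(\infty)\ge1$. ∎
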